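\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{mainagain}{Theorem \ref{main}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lr}{\leftrightarrow}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\om{\omega}\def\si{\sigma}

\begin{document}

\title{A closed 4-manifold of singular negative curvature with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a closed smooth 4-manifold with a locally CAT($-1$) metric
whose fundamental group fixes a point whenever it acts isometrically on a
Hilbert space or on a Hadamard manifold of any dimension. In particular,
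there is a closed aspherical 4-manifold whose fundamental group has
Kazhdan's property (T), and there is a hyperbolic Kazhdan group with
boundary $S^3$. The manifold is tiled by products of polygons, and its
fundamental group is generated by a 2-dimensional subcomplex with expanding
links.
\end{abstract}

\tableofcontents

\section{Introduction}

How far can a singular metric of nonpositive curvature on a closed 4-manifold
be from a smooth one? Davis, Januszkiewicz and Lafont \cite{DJL} found
locally CAT(0) 4-manifolds without Riemannian metrics of nonpositive
curvature, and Stadler \cite{St} showed that Gromov's branched covers of
products of surfaces are further examples. Both arguments use flat tori, and
both exclude cocompact actions on Hadamard 4-manifolds. We show that the two
geometries can be incompatible in a much stronger sense, even in strictly
negative curvature.

\begin{theorem}\label{main}
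There is a closed orientable smooth 4-manifold $M$ with a piecewise hyperbolic
locally CAT($-1$) metric such that every isometric action of a finite index
subgroup of $\pi_1(M)$ on a Hadamard manifold or on a real Hilbert space has a
fixed point.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every map from a finite cover of $M$ to a complete Riemannian manifold
of nonpositive sectional curvature is null-homotopic.
\item The group $\pi_1(M)$ is torsion-free and hyperbolic, has boundary $S^3$,
and has property (T).
\item Every finite cover of $M$ has first Betti number zero, and $\pi_1(M)$
does not contain the fundamental group of a closed aspherical 3-manifold.
\end{enumerate}
\end{corollary}

Infinite fundamental groups of closed 3-manifolds never have property (T), by
\cite{F} and geometrization. From dimension 5 on, lattices in Lie groups
provide closed aspherical manifolds with Kazhdan fundamental group. To our
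knowledge, no example was known in dimension 4, and the negatively curved
examples began with the quaternionic hyperbolic manifolds of dimension 8.
Part 3 of the corollary shows that the theorems of Agol \cite{A} and
Kahn--Markovic \cite{KM}, on virtual Betti numbers and on closed immersed
hypersurfaces in hyperbolic 3-manifolds, do not extend to locally CAT($-1$)
4-manifolds.

It is well known how to obtain Kazhdan \emph{subgroups}. The reflection trick
and relative hyperbolization embed a given aspherical complex
$\pi_1$-injectively in a closed aspherical manifold \cite{D,Hu,Be}. Manning
and Ruffoni \cite{MR} recently embedded the Kazhdan 2-complexes of \cite{LMW}
in negatively curved 3-dimensional pseudomanifolds. But the mirrors used to
close up these spaces yield codimension one subgroups, so that the ambient
groups do not have property (T).

We also start from a 2-complex $K$ with a fixed point property and build $M$
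around it. However, we make the inclusion \emph{surjective} on fundamental
groups. Section \ref{sec:tiled} provides a flexible class of locally
CAT($-1$) 4-manifolds, tiled by products of polygons (Theorem \ref{thm:cat}).
Such a manifold is described by a polyhedral 3-sphere and by gluing data.
In Section \ref{sec:ex} we choose these data so that the edges of $M$ can be
homotoped into $K$ one after the other, each across a polygon whose other sides
have already been dealt with. The difficulty is that $K$ has room for only a
limited number of such polygons, and that enlarging $K$ creates more edges
elsewhere. We break this circle by placing almost all vertices of the 3-sphere
on a single cycle and by gluing with rotations of this cycle. Then a number of
polygons which is independent of $K$ starts an induction that runs around the
whole cycle.

\section{Preliminaries}

Our reference for curvature bounds and polyhedral complexes is \cite{BH}.

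\subsection{A fixed point criterion}

The following is a version of Garland's method, as developed in
\cite{BS,Z,Wg,IN}, which allows squares.

\begin{proposition}\label{prop:fix}
Let $K$ be a finite connected 2-complex whose 2-cells are triangles and
squares. Suppose that every edge occurs $3d/7$ times in triangles and $4d/7$
times in squares, $d>0$, and that the second largest eigenvalue of the
adjacency matrix of every vertex link is at most $d/7$. Then every isometric
action of $\pi_1(K)$ on a Hadamard manifold or Hilbert space $H$ has a fixed
point.
\end{proposition}

\begin{proof}
The equivariant maps $f$ from the vertices of $\widetilde K$ to $H$ form a
finite power of $H$. Let $E(f)$ be the sum of the squared lengths of the images
of the edges of $K$. For a vertex $\om$ and a vertex $p$ of its link, let
$v_p\in T_{f(\om)}H$ be the logarithm of the image of the corresponding
neighbor, and put $w_\om=\sum_pv_p$. Then $|\nabla E|^2=4\sum_\om|w_\om|^2$.

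Let $S$ be the sum of $\langle v_p,v_q\rangle$ over all corners $pq$ of $K$.
We have
\[2\langle v_p,v_q\rangle\ge|v_p|^2+|v_q|^2-
\operatorname{dist}(\exp v_p,\exp v_q)^2.\]
So a triangle contributes at least half the sum of its squared sides. A square
contributes at least the sum of its squared sides minus the sum of its squared
diagonals, which is nonnegative in a CAT(0) space. Together with the
eigenvalue bound, this gives
\[\tfrac{3d}{14}E\le S\le\tfrac d7E+\tfrac d2\sum_\om|w_\om|^2 .\]
Hence $|\nabla E|^2\ge\frac47E$. The trajectories of $-\nabla E$ therefore
have finite length and converge to zeros of $E$, that is, to constant maps.
\end{proof}

\subsection{Expanding complexes of large girth}

The \emph{incidence graph} of a 2-complex has the edges and the 2-cells as its
vertices, and one edge for every side of a 2-cell.

\begin{lemma}\label{lem:core}
Let $\Psi$ be a finite group of order at least 4 and let $d=56|\Psi|$. For
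every $g$ and all large $n$ there are a 2-complex $K_0$ with one vertex, whose
oriented edges are of two kinds, horizontal and vertical, and a homomorphism
$\psi:\pi_1(K_0)\to\Psi$ with the following properties.
\begin{enumerate}
\item Every element of $\Psi$ is the value of exactly $n$ edges of each kind.
\item The 2-cells are triangles with sides of one kind, and squares $xyx'y'$
with $x,x'$ horizontal, $y,y'$ vertical and $\psi(xx')=\psi(yy')=1$.
\item $K_0$ satisfies the hypotheses of Proposition \ref{prop:fix}.
\item The incidence graph has girth greater than $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take one generator of each kind for every element of $\Psi$. Including
inverses, there are $m=2|\Psi|$ letters of each kind. Attach a 2-cell along
every word allowed by 2, reduced or not, where the triangles must have trivial
value. Each generator occurs $12m$ times in triangles and $16m$ times in
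squares. The adjacency matrix of the link has entries $12$ between letters of
the same kind and $16$ between letters of different kinds. Its eigenvalues are
$d=28m$, which is simple, $-4m$ and $0$.

Now replace the incidence graph by a uniformly random $n$-fold cover, given by
an independent permutation for each of its edges. This defines $K_0$. The link
of $K_0$ covers the previous link, and its adjacency matrix is a polynomial in
the permutations with matrix coefficients. If the permutations are replaced by
free generators of a free group, then the incidence graph becomes a forest and
the link becomes a $d$-regular forest. Independent random permutations,
restricted to the orthogonal complement of the constants, converge strongly in
probability to the regular representation \cite{BC}. Thus, with probability
tending to one, the new eigenvalues are at most $2\sqrt{d-1}+o(1)<d/7$. The
numbers of cycles of length $\le g$ in a random cover are asymptotically
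independent Poisson variables \cite{GJR}. So 4 holds with probability bounded
away from zero.
\end{proof}

\subsection{Extra large complexes}

A finite piecewise spherical complex is \emph{extra large} if neither the
complex nor the link of any of its faces contains a closed geodesic of length
$\le2\pi$. It is then CAT(1). We use two results of Moussong \cite{Mo}, see also
\cite[Appendix I]{D}. First, a simplicial complex with edge lengths $\ge\pi/2$
is CAT(1) if it is \emph{metric flag}, that is, if pairwise adjacent vertices
span a simplex whenever their edge lengths are those of a spherical simplex.
Second, being extra large is preserved under small changes of the shapes of the
simplices.

The Euclidean cone over a CAT(1) complex is CAT(0), and the cone over a closed
geodesic of length $2\pi$ is a flat plane in it.

\section{Manifolds tiled by products of polygons}\label{sec:tiled}

\subsection{Gluing data}

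A \emph{polyhedral sphere} is a regular PL cell decomposition $T$ of $S^3$ in
which any two faces are disjoint or intersect in a face. The word \emph{cell}
will mean a 3-dimensional face of $T$. Let $A$ be the 1-skeleton of $T$, and
let $C$ be the dual graph, whose vertices are the cells. We define
\[L\subset A*C\]
as the union of the tetrahedra $e*f$, where $e$ is an edge of $T$ and $f$ is
the edge of $C$ dual to a 2-face containing $e$. These tetrahedra arise by
merging the simplices of the barycentric subdivision of $T$ in groups of four,
so $L$ is a PL 3-sphere.

The vertices of $L$ are of two kinds. The vertices of $T$ are
\emph{horizontal} and the cells of $T$ are \emph{vertical}. The edges of $A$ and
$C$ are \emph{pure}, and the other edges of $L$ are \emph{mixed}. The
intersection property of $T$ implies:
\begin{equation}\label{flag}
\text{pairwise adjacent vertices, at most two of each kind, span a simplex of $L$.}
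\end{equation}
In particular, the link $Z(e)$ of a pure edge $e$ is a cycle without chords in
the other graph. The star $\st(p)$ of a vertex $p$ of $L$ is determined by the
vertex figure of $p$ if $p$ is horizontal, and by the boundary of $p$ if $p$ is
vertical.

Let $\Omega$ be a finite set. A system of \emph{pairings} is a fixed point
free involution $(\om,p)\lr(\om',p')$ of $\Omega\times L^{(0)}$, together with
mutually inverse isomorphisms $(\st(p),p)\cong(\st(p'),p')$ which preserve
kinds. If $\delta$ is a simplex of $L$, then the pairing at any of its vertices
moves $(\om,\delta)$ to a new pair $(\om',\delta')$. For an edge, we use its two
ends alternately until we return. This gives the \emph{cycle} of the edge. The
resulting automorphism of the star of the edge is the \emph{holonomy}. We
assume:

\medskip
{\bf(i)} Cycles of pure edges have trivial holonomy, and length $3$ or at least
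$7$.

{\bf(ii)} At a mixed edge, four steps compose to the identity.

{\bf(iii)} The only pair which can be reached from $(\om,\delta)$ both by
horizontal moves alone and by vertical moves alone is $(\om,\delta)$.

\medskip
By (i), the class of $(\om,\delta)$ under horizontal moves is the vertex set of
a point, a segment or a polygon, according to the number of horizontal vertices
of $\delta$. The same holds for vertical moves. By (ii) and (iii), the class
under all moves is the product of these two classes. For every class we take
the corresponding product of points, unit segments and regular Euclidean
polygons with unit sides. These \emph{tiles} fit together to a complex $M$ with
vertex set $\Omega$ in which every vertex link is $L$. So $M$ is a closed PL
4-manifold, and hence smoothable. Its edges are the pairings, and its 2-faces
are the cycles.

In the link of a vertex of $M$, each tetrahedron is the spherical join of its
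two pure edges. A pure edge is either \emph{short}, of length $\pi/3$, or
\emph{long}, of length in $(2\pi/3,\pi)$.

\subsection{Negative curvature}

We need the short edges to be isolated from the rest of $L$. Suppose that some
vertices of $L$ are distinguished as \emph{core vertices}. Let $U\subset L$ be
the full subcomplex spanned by them and their neighbors.

Joins of two arcs with lengths in $[\pi/3,\pi)$ are uniformly bi-Lipschitz to
each other, compatibly with faces. So there is an absolute constant $g_0\ge7$
such that a path of length $\le2\pi$ in $U$ only meets simplices within
combinatorial distance $g_0$ of each other in $U$. We assume, in the link of
every vertex of $M$:

\medskip
{\bf(iv)} If $e$ is a short edge, then its ends are core vertices and $Z(e)$
contains no core vertex. Every edge path in $U$ which joins the ends of $e$,
and uses neither $e$ nor a vertex of $Z(e)$, leaves the combinatorial
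$g_0$-neighborhood of $e$ in $U$.

\begin{proposition}\label{prop:large}
Under these assumptions, $L$ is extra large.
\end{proposition}

\begin{proof}
Let $L_t$ be obtained by giving the short edges length $t\in[\pi/3,3\pi/4]$.
Its Euclidean cone $X$, with the path metric, is a subcomplex of
$\cone(A)\times\cone(C)$. A point of $L_t$ has coordinates $x\in A$ and
$y\in C$, where $x$ is undefined on $C$ and $y$ is undefined on $A$.

\emph{Step 1: Links.} The link of a mixed edge consists of at least six arcs
of length $\pi/2$. The link of a pure edge is a cycle in $A$ or $C$. Either it
has three long edges, or it lies in $U$ and has more than $g_0$ edges by (iv).
So all links of edges are longer than $2\pi$.

Suppose that $L_t$ is CAT(1) and that all edges at a vertex $p$ have length
$\ge\pi/2$. The closed $\pi/2$-ball around $p$ is then $\pi$-convex, and it is
the spherical cone over the link of $p$. Hence a closed geodesic in this link
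gives one of the same length in $L_t$. Moreover, by (iv), the link of a core
vertex does not depend on $t$.

\emph{Step 2: $L_{3\pi/4}$ is extra large.} Three pairwise adjacent vertices of
one kind form a triangle of perimeter $>2\pi$. By \eqref{flag}, the complex is
metric flag and hence CAT(1). By Step 1, it suffices to exclude a closed
geodesic $\ga$ of length $2\pi$.

Let $x_0$ be a value of $x$ on $\ga$. If $x_0$ is a vertex, then $\ga$ runs in
the open $\pi/2$-ball around $x_0$ along an arc of length $\pi$. Suppose that
$x_0$ is interior to an edge $e$. Since the star of $e$ is the join $e*Z(e)$,
either $x$ runs through all of $e$, or $x=x_0$ along an open arc of length
$\pi$. We disregard the interior points of edges which are run through. For
every other value $x_0$ we have found a closed arc $I(x_0)\subset\ga$ of length
$\pi$ with the following property. Wherever the coordinates are defined on
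$I(x_0)$, the carrier of $x$ in $A$ contains $x_0$, and so do the cells which
span the carrier of $y$ in $C$. In the same way we obtain arcs $I(y_0)$.

The arcs $I(x_0)$ and $I(y_0)$ meet. Looking at a common point, we see that
$x_0*y_0\subset L$. Let $A'$ and $C'$ be the smallest induced subgraphs
containing all values of $x$ and $y$. Then $\ga\subset A'*C'\subset L$ by
\eqref{flag}. Since $A$ and $C$ have girth $>2\pi$, both $A'$ and $C'$ are
nonempty. The cells in $C'$ intersect in a face containing $A'$. Hence one of
the two graphs, say $C'$, is a vertex or an edge. Then $\cone(C')$ contains no
line, so the plane $\cone(\ga)\subset\cone(A')\times\cone(C')$ lies in
$\cone(A')$. This contradicts the girth of $A$.

\emph{Step 3: If $L_t$ is CAT(1), then it is extra large.} By Steps 1 and 2,
it again suffices to exclude a closed geodesic $\ga$ of length $2\pi$. If
neither coordinate of $\ga$ ever moves along a short edge, then stretching the
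short edges does not change the length of $\ga$, and $\ga$ is a closed geodesic
in $L_{3\pi/4}$. So we may assume that $x$ moves along a short edge
$e\subset A$; the case of $y$ is symmetric.

We first show that $\ga\subset U$. Every edge of $A$ or $C$ with exactly one end
in $U$ is long. Project its sector to the ray over this end by the nearest
point map, and collapse the sectors of edges without an end in $U$ to the tip.
Doing this in both factors gives a 1-Lipschitz retraction of $X$ onto
$\cone(U)$. Thus $\cone(U)$ is convex.

Let $A_0\subset A$ be the subgraph induced by the core vertices, let
$\xi:X\to\cone(A)$ be the projection, and put
\[u=|\xi|\cos\min\{\pi/2,\ d_A(x,A_0)\}.\]
Collapse $\cone(A_0)$ to the tip, and project each adjacent sector of angle
$\pi/2$ orthogonally to its far side. This gives a 1-Lipschitz retraction of $X$
onto $\{u=0\}$ which moves each point by $u$. As $u$ is 1-Lipschitz, it is the
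distance from a convex set, and so it is convex. If $u$ vanished on a line in
the plane $\cone(\ga)$, then it would be linear on both half-planes. But on
some sector of this plane, $u$ is the norm of a linear map of rank two. Hence
$\ga\cap\{u=0\}$ is empty or an arc of length $<\pi$. The rest of $\ga$ lies in
$U$, and convexity gives $\ga\subset U$.

For a suitable interior point $x_0$ of $e$, the curve $\ga$ crosses the disc
$x_0*Z(e)$ transversally in a point $z\notin C$. The cycle $Z(e)$ is
$\pi$-convex in $C$, because it has no chords and the edges leaving it are long.
So the cone over the disc is convex in $\cone(A)\times\cone(C)$, and hence in
$X$. All points of the disc have distance $<\pi$ from $z$. It follows that $\ga$
meets the disc only in $z$.

To each point of $\ga\setminus\{z\}$ we assign a vertex of its carrier which is
not in $Z(e)$. If the carrier contains $e$, we take the end of $e$ on the same
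side of the disc. This produces an edge path which contradicts (iv).

\emph{Step 4.} The set of $t$ for which $L_t$ is extra large is open, and it
contains $3\pi/4$. It is closed by Step 3, since the CAT(1) condition passes to
limits. So it contains $\pi/3$.
\end{proof}

\begin{theorem}\label{thm:cat}
If conditions (i)--(iv) hold, then the closed 4-manifold $M$ carries a
piecewise hyperbolic locally CAT($-1$) metric.
\end{theorem}

\begin{proof}
Every tile is inscribed in a sphere, which we center at $0$. Replace it by the
convex hull of the points $(\varepsilon v,\sqrt{1+\varepsilon^2|v|^2})$ in the
hyperboloid model, where $v$ runs through its vertices. This polytope has the
same combinatorial type, and the distances of its vertices satisfy
$\cosh d=1+\varepsilon^2|v-v'|^2/2$. So the new tiles still fit together. As
$\varepsilon\to0$, the vertex links converge to the Euclidean ones. By
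Proposition \ref{prop:large} they are CAT(1) for small $\varepsilon$.
\end{proof}

\section{An example}\label{sec:ex}

We will construct $T$ so that $L$ contains the link of a complex $K_0$ from
Lemma \ref{lem:core}, and pairings so that $M$ contains a finite cover $K$ of
$K_0$. Sections \ref{sec:hb} and \ref{sec:sphere} describe how to obtain $T$
from a finite group $\Phi$ and a finite list of auxiliary pieces. The constants
appearing there do not depend on this input. This allows us to choose the input
in Section \ref{sec:input} in terms of these constants.

All vertices of $L$ except the core vertices will be colored. Four colors for
cells, namely the elements of $(\Z/2)^2$, and three colors for vertices of $T$
are called \emph{standard}. Three further colors $\rho,\tau,\tau'$ are
\emph{reserved}.

\subsection{A handlebody}\label{sec:hb}

Let $S$ be a triangulated 2-sphere. The \emph{horizontal ball} with
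\emph{pattern} $S$ is the cone $p*S$. The \emph{vertical ball} with pattern $S$
is a single cell $p$ with boundary $S$. In both cases $p$ will be a vertex of
$L$, and we use the same letter for the ball. Two balls $p,p'$ can be
\emph{joined} at \emph{marks} of their patterns in three ways.

\begin{itemize}
\item[(H)] Both balls are horizontal. A mark is a vertex of valence four whose
triangles have the colors $(0,0),(1,0),(1,1),(0,1)$ in cyclic order. We connect
the stars of the two marks by the product of such a star with an interval,
matching colors, and triangulate its outer annulus using a middle layer of four
vertices. Then we merge each of the four prisms with the two tetrahedra at its
ends into one cell, a \emph{sector}. The marks disappear, and $pp'$ becomes an
edge which lies in four pentagons.
\item[(V)] Both balls are vertical. A mark is a triangle whose vertices have the
standard colors. We identify the two marks, matching colors.
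\item[(M)] $p$ is horizontal and $p'$ is vertical. A mark is a triangle with
vertices numbered $1,2,3$. We identify the two marks and erase the triangle, so
that the tetrahedron over it becomes part of the cell $p'$.
\end{itemize}

In each case $pp'$ will be an edge of $L$, and the vertex figure of the center
of a horizontal ball is still its pattern. Marks on one ball have distance at
least 5, except that on the plugs introduced below marks of kind (H) need only
be non-adjacent. We use the following balls.

\medskip
\emph{The central ball.} Fix, once and for all, a triangulated sphere $S_h$
with a Hamiltonian cycle containing consecutive vertices
$\al_{-1},\dots,\al_{32}$. The eight vertices
\[\al_i,\qquad i\in\{0,4,8,12,16,21,26,31\},\]
are the \emph{horizontal gates}. We require that they have valence four and
mutual distance at least four, that the cycle crosses their stars through
opposite neighbors, and that their links have no chords and no edges on the
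cycle. (Start with a triangulation which has these local properties, extend the
path to a simple closed curve through all vertices, and subdivide along it.)
Form the cone $h*S_h$. To the star of each gate in $S_h$ attach the cone from
the gate over a triangulated disc with the same boundary and without chords.
The gate becomes an interior vertex. Its star is used as a horizontal ball, with
marks far inside the disc.

\emph{Auxiliary balls.} These are the \emph{plugs}, which can be horizontal or
vertical, and the \emph{vertical gates}. Each vertical gate is attached to a
cell of a horizontal plug. To do so, we subdivide a boundary triangle of this
cell so that it has a small triangle in its interior, and identify the small
triangle with a mark of kind (V) of the gate.

\emph{Core balls.} Let $K_0$ be given by Lemma \ref{lem:core} for
$\Psi=\Phi\times\{\pm1\}$, and write $\psi=(\varphi,\operatorname{sgn})$. For
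every edge $s$ of $K_0$ we take two balls $s^+,s^-$ of the kind of $s$,
corresponding to its initial and terminal end. These are the core vertices. The
two balls have the same pattern, with one mark for each occurrence of $s$ in a
2-cell. We make a joint for every corner of $K_0$.

\emph{Wires.} A \emph{wire} of \emph{value} $\phi\in\Phi$ leads from a mark of a
gate or plug $p$ to a mark of a gate or plug $p'$ of the same kind. It consists
of seven edges $s_1,\dots,s_7$ of $K_0$ of this kind with
$\varphi(s_1\cdots s_7)=\phi$. Each $s_i$ receives one more mark, and we use
these marks to join $p$ to $s_1^+$, $s_i^-$ to $s_{i+1}^+$, and $s_7^-$ to $p'$.

\medskip
We specify the gates, the plugs, and the ends and values of the wires
\emph{before} we choose $K_0$. For large $n$, the edges of all wires can then be
chosen pairwise far apart in the incidence graph, with any prescribed signs.
Let $J$ be the graph whose vertices are the balls and whose edges are the joints
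and the attachments of the vertical gates. Its part away from the core balls is
a forest. Hence we can make the girth of $J$ as large as we please.

Let $B$ be the union of the balls. We can arrange that $B$ is orientable.
Orient the union of the central and auxiliary balls. Orient $s^\pm$ so that
their identification reverses orientation exactly if $\operatorname{sgn}(s)=1$.
Along a 2-cell or a wire, choose the cyclic orders of the colors or numbers at
the marks one after the other, so that all joints but the last respect
orientations. Whether the last one does depends only on the product of the
signs. For a 2-cell this product is $1$, which is the right value. For a wire
we prescribe the right value.

Finally, for every cell of $B$ which is not a vertical ball and does not
contain $h$, we subdivide one of its triangles in $\partial B$ by a
\emph{private vertex} of valence three. The cell itself is not subdivided.
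Now $B$ is an orientable handlebody with triangulated boundary. Since $J$ has no
short cycles, any two faces of $B$ are disjoint or intersect in a face.

\subsection{Completion to a sphere}\label{sec:sphere}

A vertex which is adjacent to nearly all others is a classical device in the
construction of neighborly 3-manifolds, see \cite{Wk}. We need a version with
control on valences.

\begin{lemma}\label{lem:sphere}
There is an absolute constant $D$ such that $B$ extends, after one flip at $h$,
to a polyhedral sphere $T_0$ whose new cells are tetrahedra and which has the
following properties.
\begin{itemize}
\item[(a)] The link of $h$ has a Hamiltonian cycle $(\al_i)_{i\in\Z/N}$ with
$4\mid N$, extending $\al_{-1},\dots,\al_{32}$. It contains all vertices of
$T_0$ except $h$, the core vertices and the plugs.
\item[(b)] No new edge joins two vertices of $B$ other than $h$. The new
tetrahedra resting on triangles of vertical balls have distinct apexes, which
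are not in $B$.
\item[(c)] There is a set of \emph{tame} vertices among the $\al_i$, including
the private ones. They have valence at most $D$, they are not gates, and in $L$
they are not adjacent to core vertices, gates or plugs.
\item[(d)] Every edge of the cycle, and every cell other than a vertical ball,
contains a tame vertex or a horizontal gate.
\end{itemize}
\end{lemma}

\begin{proof}
Embed $B$ in $S^3$. Extend the triangulation of $\partial B$ to the exterior,
using a standard triangulation of a collar, and take the derived subdivision
relative to $\partial B$. This makes $\partial B$ full in the exterior, so the
intersection property holds. Next, put a new vertex into each exterior
tetrahedron and perform a 2--3 flip at each old exterior triangle not in
$\partial B$. Call the new vertices \emph{free}. They have valence at most 8 and
span a connected graph. Every vertex of the exterior is adjacent to a free
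vertex, and every exterior tetrahedron contains one.

Choose a triangle of $S_h\cap\partial B$ with an edge on the Hamiltonian cycle,
away from $\al_{-1},\dots,\al_{32}$. Flipping it makes a free vertex adjacent to
$h$, and we insert this vertex into the cycle.

Now let $z$ be a free vertex on the cycle, with neighbors $x,y$ on the cycle,
and let $v\neq h$ be a neighbor of $z$ which is not adjacent to $h$. The
1-skeleton of the link of $z$ is 3-connected. By the augmenting form of Menger's
theorem, it contains three internally disjoint paths from $h$ to $v$, one of
which starts with the edge $hx$. They cut the link into three discs. Replace
$z$ by three free vertices $z_1,z_2,z_3$, its \emph{descendants}. Cone the
$i$-th disc from $z_i$, join $z_iz_j$ to the path between the $i$-th and the
$j$-th disc, and fill in the three tetrahedra $hvz_iz_j$. In the link of $h$,
the vertex $x$ is adjacent to two of the $z_i$, and $y$ is adjacent to at least
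one. So, after renumbering, we can reroute the cycle as $x,z_1,z_2,v,z_3,y$.

Choose a spanning tree of the original free vertices, rooted at the first
inserted one, and attach every other vertex missing from the cycle in (a) as a
leaf. Insert these vertices in the order given by the tree, each by a move at a
descendant of its parent. An original free vertex ends up with at most 17
descendants. Two vertices other than $h$ are adjacent only if their ancestors
were equal or adjacent. So valences, except that of $h$, grow by a bounded
factor. At most three subdivisions of an edge of the cycle between free vertices
give $4\mid N$; the vertices added here are also called free.

All moves retriangulate balls made of tetrahedra, and $h$ lies only in
tetrahedra. So the intersection property and (b) are preserved. We declare tame
the free vertices, the private vertices, and the vertices of $S_h$ at distance
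at least two from the gates. Then (c) and (d) hold.
\end{proof}

\begin{lemma}\label{lem:color}
There is a finite palette, independent of all choices, with the following
property. Give $h$ the color $\tau'$ and all gates the color $\rho$. Prescribe
colors other than $\tau,\tau'$ for the horizontal plugs and the color $\rho$
for the vertical plugs. Prescribe proper colorings by unreserved colors for the
cells at the horizontal gates and plugs, standard at the marks and at $h$, and
equal for equal patterns. Then the remaining non-core vertices and cells of
$T_0$ can be given unreserved colors, standard at the marks, so that:
\begin{itemize}
\item[(a)] Adjacent vertices have different colors, and so do adjacent cells.
\item[(b)] The identification of two balls with the same pattern preserves the
colors of their non-core neighbors in $L$ of the other kind.
\item[(c)] The identification of $s^+$ with $s^-$ changes the color of every
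neighbor of the same kind which does not come from a joint.
\item[(d)] The cells at a tame vertex have distinct colors. Cells which contain
$h$ but no gate have non-standard colors.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a joint of kind (M). It is a corner of a square of $K_0$, and it lies
on one of the two vertical and one of the two horizontal sides. Color each
vertex of the mark according to its number and to this vertical side. Color the
cell across the opposite edge of the mark according to the same number and to
the horizontal side. This takes twelve colors in total and gives (b) and (c)
there.

The other cells of the horizontal core balls are colored greedily, pattern by
pattern. Each remaining cell is a tetrahedron which has to avoid a number of
colors bounded in terms of $D$. So these can be colored greedily, too.

For the other vertices we use disjoint sets of colors for different groups.
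Patterns are planar, so boundedly many colors suffice for them. We use one set
for the vertical patterns, one for $S_h$ and the discs of the gates, and two
sets for the other horizontal balls, in order to separate $s^+$ from $s^-$ and
to avoid the color of a plug. The non-free vertices off $B$ are colored by the
dimension of the simplex whose barycenter they are. The remaining vertices have
bounded valence.
\end{proof}

We now pass from $T_0$ to $T$. Let $R\ge5$ be odd. The cycle $(\al_i)$ cuts the
link of $h$ into two discs $D_0,D_1$. We replace $h$ by a path of \emph{hubs}
$\be_1,\dots,\be_R$, and its star by $\be_1*D_0$, $\be_R*D_1$ and the
\emph{block tetrahedra}
\[\al_i\al_{i+1}\be_j\be_{j+1},\qquad i\in\Z/N,\quad 1\le j<R.\]
Such a tetrahedron lies in \emph{row} $j$ and gets the color $(i,j)\bmod2$. We
prescribe that a cell of $T_0$ containing $h$, a gate and the edge
$\al_i\al_{i+1}$ has color $(i,k)\bmod 2$ if it lies over $D_k$. Even hubs get
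the color $\tau$, and odd hubs the color $\tau'$. The coloring remains proper.
The link of an even hub is the suspension of the cycle $(\al_i)$, and its
rotation by four steps preserves the colors of the cells. In the vertex figure
of a horizontal gate, every $\be_j$ has the form of a mark of kind (H).

The \emph{type} of a tame vertex $\al_i$ consists of its color, the residue
$i\bmod4$, and the isomorphism class of its vertex figure in $T_0$, together
with the colors of the triangles, the positions of $h,\al_{i-1},\al_{i+1}$, and
the side $D_0$. We list all types which are compatible with Lemmas
\ref{lem:sphere}(c) and \ref{lem:color}(d), whether they occur or not. This
finite list is independent of all choices. A type $t$ and the number $R$
determine the colored vertex figure $S_t$ in $T$. In $S_t$, the even hubs have
the form of marks of kind (H).

\subsection{The auxiliary data and the pairings}\label{sec:input}

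\emph{The group.} Consider the Coxeter group generated by the palette in which
all products of two distinct generators have order 4. It is residually finite.
Let $\Phi$ be a finite quotient which has the same abelianization and is
injective on a very large ball. Its Cayley graph, with edges $\{\om,\om\si\}$,
has girth 8, and the cosets $\om\langle\si,\si'\rangle$ are octagons.

We choose points of $\Phi$ at mutual distance greater than 30, namely two
\emph{base points} and, for every type $t$ and every left coset of every
subgroup generated by three colors, a \emph{$t$-point} in this coset. To see
that this is possible, form the graph of all pairs consisting of a requirement
and a candidate point, where two pairs are adjacent if their points are too
close. Its maximal degree $\Delta$ is bounded independently of $\Phi$. Three
colors generate an infinite Coxeter group, so we may assume that every
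requirement has at least $2\Delta$ candidates. Then there is an independent
transversal \cite{Ha}.

\medskip
\emph{The hubs.} To every even index $j$ we attach a fixed point free involution
$\tau_j$ of $\Phi$ and a function $f_j:\Phi\to\{0,4\}$ with
$f_j(\om\tau')=f_j(\om)$.

For $j=2$ let $\tau_2(\om)=\om\tau$. Let $f_2=4$ exactly at the $t$-points, for
all $t$, and at their $\tau'$-neighbors.

There is one further even index $j$ for every pair $(\epsilon,\si)$, where
$\epsilon=\{\om,\om\si'\}$ is an edge of the Cayley graph and
$\si,\si'\notin\{\tau,\tau'\}$ are colors. This determines $R$. Let $o$ be a base
point at distance at least 15 from $\om$. The involution $\tau_j$ is right
multiplication by $\tau$, except that
\[\om\lr o\tau,\qquad \om\si'\lr o\si\tau,\qquad o\lr\om\tau,\qquad
o\si\lr\om\si'\tau .\]
Let $f_j=4$ exactly at $\om$, $\om\si'$ and their $\tau'$-neighbors.

Let $G_j$ be the Cayley graph with the $\tau$-edges replaced by the
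$\tau_j$-edges. It has girth at least 7. Indeed, each of the four new edges has
one of $o\tau,o\si\tau,\om\tau,\om\si'\tau$ as an end. A path of old edges from
such a point to another end of a new edge has length at least 5, and at least 6
if it passes between the vicinities of $o$ and $\om$.

\medskip
\emph{The plugs.} Plugs come in pairs $P,P'$ with a common pattern and a common
color $\si$. Each pair has a \emph{site} $\om_0\in\Phi$ and a \emph{chain}
\[P'=v_0,\ v_1,\dots,v_r,\ v_{r+1}=P\]
of vertices of $L$ with canonically isomorphic stars.
\begin{itemize}
\item For every $t$-point $\om_0$ there is a pair of horizontal
\emph{type plugs} with pattern $S_t$ and the color of $t$. The vertices
$v_1,\dots,v_r$ are all tame vertices of type $t$, possibly none. They are
listed in their order along the cycle, starting after the gates in their residue
class mod 4. We attach a vertical gate to every cell at $P$.
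\item For every gate $F$, horizontal or vertical, and every edge
$\{\om_0,\om_0\rho\}$ there is a pair of plugs of color $\rho$ with the kind and
pattern of $F$. Here $r=1$ and $v_1=F$. The pattern of a horizontal gate is its
vertex figure in $T$.
\end{itemize}

\emph{The pairings.} Let $\Omega=\Phi\times\Phi$. Horizontal pairings only
involve the first factor and vertical pairings only the second, and we suppress
the other factor.
\begin{itemize}
\item \emph{Core vertices:} $(\om,s^+)\lr(\om\varphi(s),s^-)$.
\item \emph{Plugs and chains:} $(\om,P)\lr(\om\si,P')$ for $\om\ne\om_0$, and
$(\om_0,v_{k+1})\lr(\om_0\si,v_k)$ for $0\le k\le r$.
\item \emph{Even hubs:} $(\om,\be_j)\lr(\tau_j\om,\be_j)$, by the rotation which
fixes $\be_{j\pm1}$ and sends $\al_i$ to $\al_{i+f_j(\tau_j\om)-f_j(\om)}$.
\item \emph{Mirrors:} in all other cases $(\om,p)\lr(\om\si,p)$ by the identity,
where $\si$ is the color of $p$.
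\end{itemize}
In the first two cases we use the canonical isomorphisms of stars. Every
pairing preserves the colors of the non-core vertices of the other kind.

\medskip
\emph{The wires.} A cycle which enters a wire of value $\phi$ at $\om$ leaves it
at $\om\phi$. By a wire from a mark at $\om$ to a mark at $\om'$ we therefore
mean a wire of value $\om^{-1}\om'$ between these marks.

For a horizontal gate $\al_i$, let $[\om,i,j]$ be the position $\be_j$ in the
plug paired with $(\om,\al_i)$, taken at $\om\rho$. For a vertical gate $F$, let
$[\om,F]$ be the position of the attaching triangle in the plug paired with
$(\om,F)$, again taken at $\om\rho$. We use the following wires.
\begin{itemize}
\item[(W1)] For every pair of plugs of color $\si$, a wire of value $\si$ between
corresponding marks of $P$ and $P'$. For type plugs the mark is $\be_4$.
\item[(W2)] For every gate and each of its plugs, a wire of value $\rho$ between
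corresponding marks. The pattern of a gate is chosen large enough to provide new
positions for all marks needed in (W1) and (W2).
\item[(W3)] For even $j$ and every pair $\{\om,\tau_j\om\}$, a wire from
$[\om,4+f_j(\om),j]$ to $[\tau_j\om,4+f_j(\tau_j\om),j]$. For odd $j$ and every
pair $\{\om,\om\tau'\}$, a wire from $[\om,12,j]$ to $[\om\tau',12,j]$.
\item[(W4)] For $i\in\{16,21,26,31\}$ and every $j$ belonging to a pair
$(\epsilon,\rho)$, with base point $o$, a wire from $[o\tau,i,j]$ to
$[o\rho\tau,i,j]$.
\item[(W5)] For every pair of type plugs, a wire from the mark $\be_2$ of $P'$ at
$\om_0\si$ to $[\om_0\tau,i,2]$, and a wire from the mark $\be_2$ of $P$ at
$\om_0$ to $[\om_0,i',2]$. Here $i\in\{16,21,26,31\}$ and
$i'\in\{0,21,26,31\}$ have the residue of the type.
\item[(W6)] For every vertical gate $F$, attached to a cell of color $\si$, and
every pair $\{\om,\om\si\}$, a wire from $[\om,F]$ to $[\om\si,F]$.
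\end{itemize}
No position is used twice. On any plug, the indices $j$ of the marked positions
$\be_j$ have the same parity, so these marks are non-adjacent.

Note the order of the choices. The palette and the types come first, then
$\Phi$ and $R$, then the plugs, gates and wires, and only then $K_0$ and $T$. The
inner members of the chains of the type plugs depend on $T$, but they are only
used to define the pairings.

\subsection{Verification of the conditions}

\begin{claim}
Conditions (i)--(iv) hold.
\end{claim}

\begin{proof}
(i) At a joint of kind (H) or (V), the vertices of the link of the edge have
distinct colors. So every cycle through such a joint has trivial holonomy. It
is either a triangle coming from $K_0$, or it contains a whole wire and has
length at least 7.

Any other cycle involving a core vertex passes through an edge $s^+p$, where
all pairings at $p$ and at the corresponding neighbor $p'$ of $s^-$ are mirrors.
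After four steps it returns to the same edge of $L$ by the identity, and $\om$
is multiplied by $\varphi(s)\si'\varphi(s)^{-1}\si$. Here $\si\neq\si'$ are the
colors of $p$ and $p'$, by Lemma \ref{lem:color}(c). This element is nontrivial
in the abelianization. So the length is at least 8.

It remains to treat the cycles without core vertices. Call an edge a
\emph{block edge} if it lies in a block tetrahedron, or if it is the
corresponding edge at a plug. Moves take block edges to block edges and preserve
the rows of the block tetrahedra around them. Hence a cycle involves at most one
even hub $\be_j$. Since consecutive steps have different colors, the cycle gives
a closed walk without backtracking in the Cayley graph or in $G_j$. So its length
is at least 7.

For the edges $\be_j\be_{j\pm1}$ with $j$ even, the holonomy is the rotation by
the total change of $f_j$, which is zero. Around any other block edge, two
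adjacent cells are singled out by their rows and colors, so the holonomy is
trivial. Around any other edge at a tame vertex, all cells have distinct colors.
The remaining cycles only use identities and canonical identifications of copies
of one pattern.

(ii) Consider a vertex $a$ of a cell $c$. If $c$ is not a vertical ball, then
all pairings at $c$ are mirrors. The pairing at $a$ takes $c$ to another such
cell of the same color, so the two moves commute. If $c$ is a vertical ball and
$a$ is not a core vertex, the same argument applies with the roles exchanged.
Otherwise $ac$ is a joint of kind (M). Its cycle follows a square of $K_0$ and
preserves the numbers of the marks. It closes up by Lemma \ref{lem:core}.2.

(iii) A pair reached in both ways has the same coordinates in $\Phi\times\Phi$ as
the initial one. If all vertices of $\delta$ of one kind have only mirror
pairings, it also has the same simplex. Otherwise $\delta$ contains a joint of
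kind (M), and its other vertices have only mirror pairings. Horizontal moves
keep it at the two ends of a horizontal side of the square, and vertical moves
keep it at the two ends of a vertical side. So a common pair lies at the initial
corner, and there its simplex is $\delta$.

(iv) The short edges $e$ are the corners of the triangles of $K_0$, and $Z(e)$
consists of four sectors or of the three vertices of a mark. A vertex of $U$ is a
vertex or a cell of $B$, or a tetrahedron resting on a vertical core ball. Assign
to it the ball, or the two joined balls, to which it belongs or on which it
rests. By Lemma \ref{lem:sphere}(b), adjacent vertices of $U$ are assigned to
equal or adjacent vertices of $J$. Moreover, one can pass directly between the two
balls of the joint $e$ only along $e$ or through a vertex of $Z(e)$. For kind
(H), this is because the middle layer of the annulus is not in $U$. An edge path
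as in (iv) thus gives a loop in $J$ which runs through $e$ exactly once. If the
girth of $J$ is large enough, then (iv) follows.
\end{proof}

\subsection{The fundamental group}

The pairings at core vertices, with their triangles and squares, form a
subcomplex $K\subset M$ which contains all vertices. It is the cover of $K_0$
defined by sending horizontal edges to $(\varphi,1)$ and vertical edges to
$(1,\varphi)$ in $\Phi\times\Phi$. In particular, $K$ and $M$ are connected.

Call an edge of $M$ \emph{dependent} if it is homotopic, relative to its
endpoints, to a path in $K$. If all sides of a 2-face but one are dependent, then
so is the last one.

\begin{claim}\label{cl:hor}
All horizontal edges are dependent.
\end{claim}

\begin{proof}
An edge $(\om,P)\lr(\om\si,P')$ bounds a polygon together with a wire (W1), and
an edge at a gate bounds a polygon together with a wire (W2). An edge at a hub
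bounds a polygon together with two edges at gates and a wire (W3). So all these
edges are dependent.

Next we treat the mirror edges at the vertices $\al_i$. We use induction along
each residue class mod 4, starting from the gates
$\al_{16},\al_{21},\al_{26},\al_{31}$. Consider a mirror edge at $\al_{i+4}$ over
$\epsilon=\{\om,\om\si'\}$. Let $\si$ be the color of $\al_i$, and let $j$ be the
index of $(\epsilon,\si)$. We follow the polygon through the corner
$\al_{i+4}\be_j$. After our edge, it takes the hub edge from $\om\si'$ to
$o\si\tau$, which rotates $\al_{i+4}$ to $\al_i$. Before our edge, it takes the
hub edge from $o\tau$ to $\om$, which rotates $\al_i$ to $\al_{i+4}$. If $\al_i$
is a gate, then the polygon is completed by two edges at this gate and a wire
(W4). Otherwise it is completed by the path $\si\tau\si\tau\si$ from $o\si\tau$
to $o\tau$. This path consists of two hub edges and three edges at $\al_i$. The
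latter are mirrors, since they are far from all $t$-points, and they are
dependent by induction. So our edge is dependent.

It remains to consider the chain of a pair of type plugs, with type $t$ and site
$\om_0$. We follow the polygons through the corners $\al_i\be_2$. Let $\si_i$
be the color of a vertex $\al_i$ which is not a gate. From $\om_0\si_i$, the
polygon runs along seven edges of the octagon $\om_0\langle\si_i,\tau\rangle$ to
$\om_0$. These are hub edges and mirror edges. Only the last one, from
$\om_0\tau$ to $\om_0$, rotates the cycle, so the polygon arrives at the corner
$\al_{i+4}\be_2$. Unless $\al_{i+4}$ is a gate or has type $t$, it continues along
a mirror edge to $\om_0\si_{i+4}$, and the process repeats.

For $1\le k<r$, this gives a path of dependent edges from $(\om_0\si,v_k)$ to
$(\om_0,v_{k+1})$, which the chain edge between these two pairs closes up. In the
same way, $(\om_0\si,v_r)$ leads forward to a gate at $\om_0$, and $(\om_0,v_1)$
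leads backward to a gate at $\om_0\tau$. These two polygons are completed by an
edge at the gate, a wire (W5), and the last, respectively the first, chain edge.
So all chain edges are dependent.
\end{proof}

\begin{claim}\label{cl:ver}
All vertical edges are dependent.
\end{claim}

\begin{proof}
The edges at vertical plugs and gates are dependent by (W1) and (W2). By (W6),
so are all edges belonging to the cells at a type plug $P$.

Let $c$ be a cell which is not a vertical ball, and let $\om$ be in the first
factor of $\Omega$. Consider the equivalence relation generated by
$(\om,c)\sim(\om',c')$ whenever the pairing at a vertex of $c$ takes one pair to
the other. The corresponding vertical edges are opposite sides of squares whose
other sides are horizontal. By Claim \ref{cl:hor}, it suffices to show that
$(\om,c)$ is equivalent to a cell at a type plug $P$.

If $c$ contains a horizontal gate, we pass to a cell at a plug of this gate,
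which contains a private vertex. So, by Lemma \ref{lem:sphere}(d), we may assume
that $c$ contains a tame vertex $v$, of type $t$. Any such cell contains three
pairwise adjacent vertices, including $v$, each of which is an odd hub or an
$\al_i$ other than a gate. Indeed, $v$ is not adjacent to a gate, and either $c$
is a tetrahedron or $v$ is its private vertex. These three vertices have distinct
colors.

If $\si$ is one of these colors, then $(\om,c)\sim(\om\si,c)$ for all $\om$. This
is clear if the pairing in question is a mirror. Otherwise it is a chain edge, and
we go around the other seven edges of an octagon, using a second one of the three
vertices. These seven edges are mirrors, because the sites of the type plugs are
far apart and the second vertex has a different color.

Thus we can move $\om$ within a coset of a subgroup generated by three colors, and
hence to a $t$-point $\om_0$. We have $v=v_k$ in the chain with site $\om_0$. With
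$\si$ the color of $v$, we get
$(\om_0,c)\sim(\om_0\si,c)\sim(\om_0,c')$ for a cell $c'$ at $v_{k+1}$. Repeating
this step, we arrive at $v_{r+1}=P$.
\end{proof}

By Claims \ref{cl:hor} and \ref{cl:ver}, the homomorphism $\pi_1(K)\to\pi_1(M)$ is
surjective. Every finite index subgroup of $\pi_1(M)$ is therefore a quotient of
the fundamental group of a finite cover of $K_0$, to which Proposition
\ref{prop:fix} applies. Using Theorem \ref{thm:cat}, and passing to the
orientation cover if necessary, we obtain:

\begin{mainagain}
There is a closed orientable smooth 4-manifold $M$ with a piecewise hyperbolic
locally CAT($-1$) metric such that every isometric action of a finite index
subgroup of $\pi_1(M)$ on a Hadamard manifold or on a real Hilbert space has a
fixed point.
\end{mainagain}

\begin{proof}[Proof of Corollary \ref{cor}]
Deck groups act freely, so a map as in 1 is trivial on fundamental groups. Its
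target is aspherical, so it is null-homotopic. The universal cover of a piecewise
hyperbolic locally CAT($-1$) closed PL 4-manifold has boundary $S^3$
\cite[Section 3]{DJ}, and the fixed point property for Hilbert spaces is property
(T) \cite{BHV}. This gives 2 and the first part of 3. If $\pi_1(M)$ contained the
fundamental group of a closed aspherical 3-manifold, which we may take to be
orientable, then the corresponding cover of $M$ would have two ends by Poincar\'e
duality. But a Kazhdan group has at most one end relative to any subgroup
\cite{NR}.
\end{proof}

\end{document}
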